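\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\p{\partial}
\def\E{\mathcal E}
\def\RCD{\mathrm{RCD}}
\def\Mint{M^{\mathrm{int}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title{Determining a Riemannian manifold among all measurable media by measurements of waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\let\thefootnote\relax\footnotetext{MSC classes: 35R30, 35L05, 53C24}

{\em Abstract.}
We prove that a smooth compact Riemannian manifold that is simple, or carries a strictly convex function, is determined by its hyperbolic Neumann-to-Dirichlet operator among all media with bounded measurable anisotropic coefficients. This holds in every dimension $n\ge2$ and for measurements of optimal duration, although waves in the unknown medium need not have the unique continuation property. A similar theorem holds among spaces with a lower Ricci curvature bound. When the unknown medium is allowed to be arbitrarily singular, we show that it can imitate a simple manifold only by being a pull-back of it. In this sense transformation optics is the only source of perfect invisibility for scalar waves in lossless, non-dispersive media.

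\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain. Let $\rho$ be a function and $\sigma$ a symmetric matrix, both measurable, bounded and uniformly positive on $\Omega$. We study the wave equation
\begin{align}\label{eq:wave}
&\rho\,\p_t^2u-\nabla\cdot(\sigma\nabla u)=0, &&\text{in }(0,\infty)\times\Omega,
\\\nonumber& u|_{t=0}=\p_tu|_{t=0}=0, &&\text{in }\Omega,
\\\nonumber& \nu\cdot\sigma\nabla u=f, &&\text{on }(0,\infty)\times\p\Omega,
\end{align}
in the weak sense, together with its Neumann-to-Dirichlet operator
\[
\Lambda_{2T}:f\mapsto u|_{(0,2T)\times\p\Omega}.
\]
If $\Phi$ is a bi-Lipschitz homeomorphism of $\overline\Omega$ fixing the boundary points, then the coefficients
\begin{equation}\label{eq:gauge}
\frac{\rho}{|\det D\Phi|}\circ\Phi^{-1},\qquad
\frac{D\Phi\,\sigma\,D\Phi^{\mathsf T}}{|\det D\Phi|}\circ\Phi^{-1}
\end{equation}
give the same operator as $\rho$ and $\sigma$. The inverse problem asks if this is the only ambiguity.

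For smooth coefficients the boundary control method answers the question affirmatively \cite{Be,BK,KKL}. The method needs the waves sent from a part of the boundary to be dense in $L^2$ of the corresponding domain of influence, and this density comes from Tataru's unique continuation theorem \cite{Ta}. Oksanen \cite{Ok} used it to compute the volumes of domains of influence, and recovered a simple manifold from the volumes. Below Lipschitz regularity the density fails when $n\ge3$. There are H\"older continuous matrices $\sigma$ without unique continuation \cite{Pl,Mi}, and even with compactly supported eigenfunctions \cite{Fi}. Such an eigenfunction is orthogonal to every wave that is sent from the boundary.

We prove three results that need no unique continuation in the unknown medium. In each of them a smooth medium $M$ is compared with a medium $X$ giving the same measurements.

First, suppose that the travel time metric of $M$ is simple or admits a strictly convex function, and that $X$ has bounded measurable coefficients. Then $X$ is obtained from $M$ by a change of variables as in (\ref{eq:gauge}). The medium $X$ can be rough up to the boundary, and its topology is not assumed to be known.

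Second, for measurements in an open set $\omega$ of an arbitrary smooth $M$, the two media agree on the geodesic convex hull of $\omega$. Here $X$ may also be any compact space with Ricci curvature bounded below in the synthetic sense. This gives a stability theorem, in all dimensions, in which the only a priori information is a lower Ricci bound and a diameter bound.

Third, we allow $X$ to be any lossless local medium of finite mass, with coefficients that may vanish or blow up. The invisibility cloaks of \cite{GLU,PSS,GKLU} are made by applying (\ref{eq:gauge}) with a singular map. We prove the converse: if $M$ is simple, then $X$ consists of a pull-back of $M$ and of a part that the waves never enter.

Let us outline the argument. Equal measurements give an isometric embedding $U:L^2(M)\to L^2(X)$ that intertwines the wave equations. Unique continuation in $M$ and finite speed of propagation in $X$ show that $U$ cannot increase the travel time to any observation point. This is only an inequality, and the reverse one would normally come from unique continuation in $X$. We use positivity instead. By Varadhan's formula for the heat kernel, the travel times {\em between} observation points are the same in the two media. Hence, at a point of a shortest path joining two observation points, neither of the two travel times can decrease. It follows that $U$ intertwines multiplication by distance functions, so it is induced by a map from $X$ to $M$. A topological argument shows that this map is injective.

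The results are one-sided. The medium $M$ is smooth, and the whole of $X$ is recovered only under a geometric condition on $M$. We make no claim about two rough media.

Let us compare with the earlier literature. The boundary control method has been extended to limits of manifolds with bounded Ricci curvature \cite{AKKLT}, to piecewise smooth polyhedra \cite{KK}, and, by Honda and Lu \cite{HL}, to $\RCD$ spaces whose regular part has a $C^1$ Riemannian structure. Quantitative stability under bounded geometry is proved in \cite{BILL}. These works rely on unique continuation in both media. Some rough coefficients can be recovered from measurements of infinite duration by reduction to an elliptic problem, for instance when $\sigma=1$ \cite{NSU}, or on planar domains \cite{ALP}. Static measurements determine smooth anisotropic conductivities \cite{OA1}, but in three dimensions they do not determine bounded measurable ones, even scalar \cite{OA2}. To our knowledge, Theorem \ref{thm:boundary} is the first uniqueness theorem in dimensions $n\ge3$ in which the unknown anisotropic medium is merely measurable. One-sided results for smooth time-dependent metrics were obtained by Oksanen, Rakesh and Salo \cite{ORS1,ORS2} by different means.

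Several ingredients are borrowed. The isometry $U$ comes from the identity of Blagoveshchenskii \cite{Bl}. The comparison of distance functions in their pointwise order follows \cite{Ok}, and the use of equality in the triangle inequality is familiar from boundary rigidity \cite{Gr}. The strictly convex function plays the same role as in \cite{SUV}. Varadhan's formula is due to Norris \cite{No} for measurable metrics, and to Hino and Ram\'irez \cite{HR} in the generality that we need.

\section{Main results}

Throughout, $(M,g)$ is a smooth, compact and connected Riemannian manifold of dimension $n\ge2$, possibly with boundary. It is equipped with a measure $m_M$ having a smooth positive density. We write $d$ for the distance of $M$, and $\Mint$ for the interior. The manifold is {\em simple} if it is simply connected, has no conjugate points and has a strictly convex boundary. Then every geodesic minimizes distance and reaches the boundary in both directions, and $M$ lies in the interior of a larger simple manifold \cite[Section 3.8]{PSU}. A smooth function is {\em strictly convex} if its Hessian is positive definite.

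\begin{definition}
A {\em medium} is a finite measure space $(X,m)$ with a Dirichlet form $\E$ on the real space $L^2(X)$ such that $1\in D(\E)$, and $\E(u,w)=0$ whenever $(u+a)w=0$ for a constant $a$. The nonnegative self-adjoint operator associated with $\E$ is denoted by $L$.
\end{definition}

Two classes of media will be of special interest.

A {\em rough manifold} is a compact connected Lipschitz manifold $X$, possibly with boundary, with a measurable metric tensor $h$ and a measure $m$. In each chart of a finite atlas, the eigenvalues of $h$ and the density of $m$ are assumed to lie between two positive constants. The form is
\[
\E(u,u)=\int_X|du|_h^2\,dm,\qquad u\in H^1(X).
\]
Equation (\ref{eq:wave}) corresponds to $h=\rho\sigma^{-1}$ and $dm=\rho\,dx$. In particular, $M$ is a rough manifold.

An {\em $\RCD$ space} means here a compact $\RCD(K,N)$ space with $N<\infty$ and a measure of full support, with the form $\E(u,u)=\int|\nabla u|^2dm$, see \cite{AGS}. This class contains the measured Gromov--Hausdorff limits of closed manifolds with bounded dimension, bounded diameter and Ricci curvature bounded below.

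We consider two kinds of measurements, each given by a bounded operator $R:D(\E)\to H$ to a Hilbert space.
\begin{itemize}
\item {\em Boundary measurements.} Here $X$ is a rough manifold whose boundary is identified with $\p M\neq\emptyset$ by a bi-Lipschitz homeomorphism. The operator $R$ is the trace, and $H=L^2(\p M)$ with respect to a fixed smooth positive density. We set $T_0=\max_{y\in M} d(y,\p M)$.
\item {\em Measurements in a nonempty open set $\omega\subset M$.} Here $X$ {\em contains} $\omega$, that is, a subset of $X$ is identified with $\omega$ as a measure space. When $X$ is a rough manifold or an $\RCD$ space, the subset is required to be open and the identification to be a homeomorphism. The operator $R$ is the restriction to $\omega$, and $H=L^2(\omega)$. We set $T_0=\max_{y\in M} d(y,\omega)$.
\end{itemize}
In both cases $u^f$ is the solution of
\[
\p_t^2u+Lu=R^*f,\qquad u|_{t=0}=\p_tu|_{t=0}=0,
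\]
and $\Lambda_{2T}f=Ru^f|_{(0,2T)}$ for $f\in C_c^\infty((0,2T);H)$. We attach the index $M$ or $X$ to these objects when needed. The two media {\em give the same measurements} if
\begin{equation}\label{eq:data}
\Lambda^X_{2T}=\Lambda^M_{2T}\quad\text{for some }T>T_0.
\end{equation}
The threshold cannot be lowered: if $T<T_0$, then $\Lambda_{2T}$ does not depend on the coefficients near a point where the maximum $T_0$ is attained.

\begin{theorem}\label{thm:boundary}
Suppose that $M$ is simple or carries a strictly convex function. Let $X$ be a rough manifold giving the same boundary measurements as $M$. Then there is a bi-Lipschitz homeomorphism $\Phi:M\to X$ such that
\[
\Phi|_{\p M}=\mathrm{id},\qquad \Phi_*m_M=m,\qquad \Phi^*h=g\ \text{ almost everywhere}.
\]
\end{theorem}

\begin{corollary}\label{cor:scalar}
Let $\rho_0,\sigma_0\in C^\infty(\overline\Omega)$ be positive functions such that the metric $(\rho_0/\sigma_0)\,dx^2$ is simple or admits a strictly convex function. Suppose that scalar coefficients $\rho,\sigma$ in (\ref{eq:wave}) give the same boundary measurements as $\rho_0,\sigma_0$. Then $\rho=\rho_0$ and $\sigma=\sigma_0$ almost everywhere.
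\end{corollary}

We call an open set $W\subset M$ {\em convex} if it contains every distance minimizing geodesic segment that lies in $\Mint$ and has its end points in $W$. We say that $\omega$ {\em spans} $M$ if $M$ is the only convex open set containing $\omega$. By Lemma \ref{lem:span} below, an open set $\omega\supset\p M$ spans $M$ if $M$ is simple, or if there is a strictly convex function near $M\setminus\omega$.

\begin{theorem}\label{thm:hull}
Let $\omega\supset\p M$ be open and nonempty. Let $X$ be an $\RCD$ space containing $\omega$, or a rough manifold containing $\omega$ with $\p X\subset\omega$. Suppose that $X$ and $M$ give the same measurements in $\omega$. Then there are a convex open set $W\supset\omega$ and a homeomorphism $\Phi$ of $W$ onto an open subset of $X$ that fixes $\omega$ and preserves distances and measure. For a rough manifold, $\Phi^*h=g$ almost everywhere on $W$. If $\omega$ spans $M$, then $\Phi$ maps $M$ onto $X$.
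\end{theorem}

The distance on a rough manifold is defined in Section \ref{sec:support}.

\begin{corollary}\label{cor:ricci}
Let $M$ be closed, let $m_M$ be its Riemannian volume, and let $\omega$ span $M$. Let $X_j$, $j\in\N$, be closed connected Riemannian $n$-manifolds containing $(\omega,g)$ as an open Riemannian submanifold, with $\mathrm{Ric}\ge-K$ and diameter at most $D$. Suppose that their heat kernels converge to that of $M$ pointwise on $(0,\infty)\times\omega\times\omega$. Then $X_j\to M$ in the Gromov--Hausdorff sense, and $X_j$ is diffeomorphic to $M$ for large $j$.
\end{corollary}

\begin{theorem}\label{thm:any}
Let $M$ be simple and let $\omega\supset\p M$ be open. Let $X$ be any medium that contains $\omega$ and gives the same measurements in $\omega$ as $M$. Then there are a set $\omega\subset X'\subset X$ and a measurable map $\pi:X'\to M$, fixing $\omega$, such that $\pi_*m=m_M$ and, for all sources $f$ and all times $t$,
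\[
u_X^f(t)=u_M^f(t)\circ\pi\ \text{ on }X',\qquad u_X^f(t)=0\ \text{ on }X\setminus X'.
\]
Moreover, for $v\in C_c^\infty(\Mint)$, the energy density of $v\circ\pi$ is $|dv|_g^2\circ\pi$.
\end{theorem}

Here $v\circ\pi$ is extended by zero, and the energy density of a bounded $u\in D(\E)$ is the functional
\begin{equation}\label{eq:density}
\psi\mapsto\E(\psi u,u)-\tfrac12\E(u^2,\psi),\qquad \psi\in D(\E)\cap L^\infty .
\end{equation}
For an equation of the form (\ref{eq:wave}) it is integration against $\sigma\nabla u\cdot\nabla u\,dx$. Thus Theorem \ref{thm:any} says that $\pi$ pushes the coefficients of $X'$ forward to those of $M$, as in (\ref{eq:gauge}). The set $X\setminus X'$ is the cloaked region. In this generality $\pi$ need not be injective. For example, one may replace a ball in $M\setminus\overline\omega$ by two copies of it, glued along the boundary, each with half of the mass and half of the energy.

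\section{An isometry between the waves in the two media}

The only unique continuation result that we use is the following form of Tataru's theorem, see \cite{Ta} and \cite[Chapter 3]{KKL}. It concerns the smooth medium.

\begin{lemma}\label{lem:tataru}
Let $v\in L^2(M)$, $s>0$ and $u(t)=\cos(t\sqrt{L_M})v$. If $A\subset M$ is open and nonempty and $u$ vanishes on $(-s,s)\times A$, then $v=0$ on $\{d(\cdot,A)<s\}$. If the trace of $u$ vanishes on $(-s,s)\times\p M$, then $v=0$ on $\{d(\cdot,\p M)<s\}$.
\end{lemma}

\begin{lemma}\label{lem:isometry}
Assume (\ref{eq:data}). Then there is a linear isometry $U:L^2(M)\to L^2(X)$ such that
\begin{equation}\label{eq:intertwine}
UF(L_M)=F(L_X)U\quad\text{for all bounded Borel functions }F,
\end{equation}
and such that $R_XU=R_M$ and $R_MU^*=R_X$ on the domains of the forms. For measurements in $\omega$,
\begin{equation}\label{eq:identity}
Uv=v\quad\text{for all }v\in L^2(\omega).
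\end{equation}
\end{lemma}
\begin{proof}
In either medium, $\Lambda_{2T}$ is convolution in time with the operator valued distribution
\[
\lambda(t)=R\,1_{\{t>0\}}L^{-1/2}\sin(t\sqrt L)\,R^*,
\]
and it determines $\lambda$ on $(-2T,2T)$. By time reversal it also determines
\[
\p_t\big(\lambda(t)-\lambda(-t)\big)=R\cos(t\sqrt L)R^*,\qquad |t|<2T.
\]
For even $\varphi\in C_c^\infty(-T,T)$, write $\hat\varphi(\xi)=\int\varphi(t)\cos(t\xi)dt$. If $\psi$ is another such function and $\eta,\eta'\in H$, then
\[
\big(\hat\varphi(\sqrt L)R^*\eta,\ \hat\psi(\sqrt L)R^*\eta'\big)
=\big(R\,\widehat{\varphi*\psi}(\sqrt L)R^*\eta,\ \eta'\big)_H .
\]
The right-hand side is the same in the two media. Therefore
\begin{equation}\label{eq:defU}
U\hat\varphi(\sqrt{L_M})R_M^*\eta=\hat\varphi(\sqrt{L_X})R_X^*\eta
\end{equation}
defines an isometry on the span of these functions.

Fix $T'\in(T_0,T)$. By Lemma \ref{lem:tataru}, the functions with $\supp\varphi\subset(-T',T')$ already span a dense subspace of $L^2(M)$. So $U$ extends to $L^2(M)$. For such $\varphi$ and $|s|<T-T'$, we have $\cos(s\xi)\hat\varphi(\xi)=\hat\varphi_s(\xi)$, where
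\[
\varphi_s=\tfrac12\big(\varphi(\cdot+s)+\varphi(\cdot-s)\big)\in C_c^\infty(-T,T).
\]
Hence $U\cos(s\sqrt{L_M})=\cos(s\sqrt{L_X})U$ for small $s$. The formula $\cos2\theta=2\cos^2\theta-1$ extends this to all $s$, and (\ref{eq:intertwine}) follows from the spectral theorem.

In particular, $U$ and $U^*$ preserve the domains of the forms. Taking adjoints in (\ref{eq:defU}) and letting $\varphi$ tend to the delta function gives $R_MU^*=R_X$. As $U^*U=1$, also $R_XU=R_M$. For measurements in $\omega$, the adjoint of the first identity is (\ref{eq:identity}).
\end{proof}

Boundary measurements are reduced to interior ones by attaching a collar.

\begin{lemma}\label{lem:collar}
Suppose that a rough manifold $X$ gives the same boundary measurements as $M$. Let $\hat M$ be a smooth compact connected extension of $(M,g,m_M)$ with $M$ in its interior. Put $\omega=\hat M\setminus M$, and let $\hat X$ be the rough manifold obtained by gluing $\overline\omega$ to $X$ along $\p M$. Then there is an isometry $\hat U:L^2(\hat M)\to L^2(\hat X)$ satisfying (\ref{eq:intertwine}) and (\ref{eq:identity}).
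\end{lemma}
\begin{proof}
Let $\hat U$ be $U$ on $L^2(M)$ and the identity on $L^2(\omega)$. The space $H^1(\hat X)$ consists of the pairs in $H^1(X)\times H^1(\omega)$ with equal traces on $\p M$, and similarly for $\hat M$. By Lemma \ref{lem:isometry}, $\hat U$ and $\hat U^*$ preserve $H^1$, and
\[
\E_{\hat X}(\hat Uv,w)=\E_{\hat M}(v,\hat U^*w),\qquad v\in H^1(\hat M),\ w\in H^1(\hat X).
\]
Thus $\hat U$ maps $D(L_{\hat M})$ to $D(L_{\hat X})$ and intertwines the two operators.
\end{proof}

In the next lemma and in Sections \ref{sec:influence} and \ref{sec:support}, $U$ is any isometry satisfying (\ref{eq:intertwine}) and (\ref{eq:identity}). We do not assume that it is surjective.

\begin{lemma}\label{lem:one}
There is a set $X'\supset\omega$ such that $U1=1_{X'}$ and $UL^2(M)\subset L^2(X')$.
\end{lemma}
\begin{proof}
The function $e=U1$ is in the kernel of $L_X$. It equals $1$ on $\omega$, since $U(1-1_\omega)$ is orthogonal to $UL^2(\omega)=L^2(\omega)$. Let $X'=\{e=1\}$. The Markov property implies that $(1-k|e-1|)_+$ has zero energy for each $k>0$. Letting $k\to\infty$, we get $1_{X'}\in\ker L_X$.

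The heat semigroup preserves positivity and fixes $1_{X'}$, so it leaves $L^2(X')$ invariant. Then so does $\cos(t\sqrt{L_X})$. By Lemma \ref{lem:tataru}, the functions $\cos(t\sqrt{L_M})v$, with $t\in\R$ and $v\in L^2(\omega)$, span a dense subspace of $L^2(M)$. Hence the range of $U$ is in $L^2(X')$, and $e=1_{X'}$.
\end{proof}

\section{Domains of influence in an arbitrary medium}\label{sec:influence}

Let $\mathcal D_1$ be the set of bounded $u\in D(\E)$ whose energy density (\ref{eq:density}) is at most $\norm{\psi}_{L^1}$ for all $\psi$. This is the weak form of the condition $|\nabla u|\le1$. The set $\mathcal D_1$ is invariant under truncations, changes of sign and addition of constants.

We need the following theorem of Hino and Ram\'irez \cite[Theorems 1.1 and 1.2]{HR}, see also \cite{AH}. In any medium, for each set $A$ of positive measure, there is an almost everywhere largest function $d_A:X\to[0,\infty]$ that vanishes on $A$ and satisfies $\min(d_A,k)\in\mathcal D_1$ for all $k>0$. If $B$ also has positive measure and $d(A,B)=\essinf_Bd_A$, then
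\begin{equation}\label{eq:varadhan}
\lim_{t\to0}4t\log\big(e^{-tL}1_A,1_B\big)=-d(A,B)^2 .
\end{equation}
In particular, $d(A,B)=d(B,A)$. The sets $\{d_A\le s\}$ are the domains of influence of the medium. For open subsets of $M$, the quantities $d_A$ and $d(A,B)$ are the usual Riemannian distances.

Both parts of the next lemma are standard; compare \cite{CS} for the first one.

\begin{lemma}\label{lem:speed}
Let $A,B\subset X$ have positive measure.
\begin{itemize}
\item[(i)] If $u\in L^2(A)$, $w\in L^2(B)$ and $|t|<d(A,B)$, then $(\cos(t\sqrt L)u,w)=0$.
\item[(ii)] $d_A+d_B\ge d(A,B)$ almost everywhere.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $0<D<d(A,B)$. In (i) we may take $u$ and $w$ bounded. The function $\phi(t)=(\cos(t\sqrt L)u,w)$ is bounded, continuous and even, and
\[
(e^{-\tau L}u,w)=C\tau^{-1/2}\int_0^\infty e^{-t^2/4\tau}\phi(t)\,dt .
\]
By positivity, the modulus of the left-hand side is at most $\norm{u}_\infty\norm{w}_\infty(e^{-\tau L}1_A,1_B)$. So (\ref{eq:varadhan}) shows that the Laplace transform of $s\mapsto s^{-1/2}\phi(\sqrt s)$ is $O(e^{-D^2z})$ as $z\to+\infty$. The Phragm\'en--Lindel\"of and Paley--Wiener theorems give $\phi=0$ on $(0,D)$.

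For (ii), the function $D-\min(d_B,D)$ belongs to $\mathcal D_1$ and vanishes on $A$. It is therefore at most $d_A$.
\end{proof}

\begin{lemma}\label{lem:onesided}
Let $A\subset M$ be open and nonempty, and suppose that $UL^2(A)\subset L^2(\tilde A)$. Then for all $s>0$,
\[
UL^2(\{d_A<s\})\subset L^2(\{d_{\tilde A}\le s\}).
\]
\end{lemma}
\begin{proof}
Let $w\in L^2(\{d_{\tilde A}>s\})$. For $v\in L^2(A)$ and $|t|<s$, Lemma \ref{lem:speed} gives
\[
\big(\cos(t\sqrt{L_M})U^*w,\,v\big)=\big(w,\,\cos(t\sqrt{L_X})Uv\big)=0 .
\]
By Lemma \ref{lem:tataru}, $U^*w=0$ on $\{d_A<s\}$. This is the adjoint form of the claim.
\end{proof}

Let us call a nonempty open set $A\subset M$ {\em matched} if there is $\tilde A\subset X$ such that $U1_A=1_{\tilde A}$ and $UL^2(A)\subset L^2(\tilde A)$. The nonempty open subsets of $\omega$ are matched. For matched sets $A$ and $A'$, we have $(e^{-tL_X}1_{\tilde A},1_{\tilde A'})=(e^{-tL_M}1_A,1_{A'})$. Thus (\ref{eq:varadhan}) yields
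\begin{equation}\label{eq:samedist}
d(\tilde A,\tilde A')=d(A,A').
\end{equation}
The following lemma replaces unique continuation in $X$.

\begin{lemma}\label{lem:pinch}
Let $A$ be matched and let $Z\subset M$ be a Borel set. Suppose that for each $y\in Z$ there is a matched set $A'$ such that
\begin{equation}\label{eq:between}
d_A(y)+d_{A'}(y)=d(A,A').
\end{equation}
Then, for all $v\in L^2(Z)$ and all continuous $\varphi:[0,\infty]\to\R$,
\[
U\big(\varphi(d_A)v\big)=\varphi(d_{\tilde A})\,Uv .
\]
\end{lemma}
\begin{proof}
Let $y\in Z$ and $\delta>0$, and let $v$ vanish outside the ball $B(y,\delta)$. By Lemma \ref{lem:onesided}, almost everywhere on the set where $Uv\ne0$,
\[
d_{\tilde A}\le d_A(y)+\delta,\qquad d_{\tilde A'}\le d_{A'}(y)+\delta .
\]
On the same set, Lemma \ref{lem:speed}(ii), (\ref{eq:samedist}) and (\ref{eq:between}) give
\[
d_{\tilde A}\ge d(A,A')-d_{\tilde A'}\ge d_A(y)-\delta .
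\]
Let $I$ be a compact interval. We cover $Z\cap\{d_A\in I\}$ by countably many balls of radius $\delta$ centered in this set, and let $\delta\to0$. It follows that
\begin{equation}\label{eq:levels}
UL^2(Z\cap\{d_A\in I\})\subset L^2(\{d_{\tilde A}\in I\}).
\end{equation}

Now let $v\in L^2(Z)$, and let $v_k$ be its restriction to $\{k\delta\le d_A<(k+1)\delta\}$. By (\ref{eq:levels}), $Uv_k$ vanishes outside $\{k\delta\le d_{\tilde A}\le(k+1)\delta\}$, and each point lies in at most two of the latter sets. So both $U(\varphi(d_A)v)$ and $\varphi(d_{\tilde A})Uv$ differ from $\sum_k\varphi(k\delta)Uv_k$ by at most
\[
2\norm{v}\sup_{|s-s'|\le\delta}|\varphi(s)-\varphi(s')|
\]
in norm. This tends to zero with $\delta$.
\end{proof}

We will verify (\ref{eq:between}) as follows. Suppose that $y$ lies on a minimizing geodesic from $a$ to $a'$, and that $A=B(a,\epsilon)$ and $A'=B(a',\epsilon')$ do not contain $y$. Then both sides of (\ref{eq:between}) are equal to $d(a,a')-\epsilon-\epsilon'$.

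\begin{proof}[Proof of Theorem \ref{thm:any}]
Let $U$ be given by Lemma \ref{lem:isometry}, and let $Z=M\setminus\omega$. Choose a dense sequence $a_j$ in $\omega\cap\Mint$ and balls $A_j\subset\omega$ centered at $a_j$. If $y\in Z$, then the geodesic from $a_j$ through $y$ continues to a point of $\omega$ and is minimizing. So Lemma \ref{lem:pinch} applies to $A_j$ and $Z$. Put
\[
r=(d_{A_j})_{j\in\N}\ \text{ on }Z,\qquad \tilde r=(d_{\tilde A_j})_{j\in\N}\ \text{ on }X'\setminus\omega .
\]
By Lemmas \ref{lem:one} and \ref{lem:onesided}, $U1_Z=1_{X'\setminus\omega}$, and both maps take values in the compact space $[0,\operatorname{diam}M]^{\N}$, up to a null set.

The continuous map $r$ is injective. Indeed, if $y\ne y'$, extend the geodesic from $y'$ through $y$ to a point $a\in\omega\cap\Mint$. Then $d(a_j,y)<d(a_j,y')$ for $a_j$ near $a$. This is the argument that verifies condition (G) in \cite{Ok}.

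Repeated use of Lemma \ref{lem:pinch} gives, for each polynomial $P$ in finitely many variables,
\[
U\big(P(r)1_Z\big)=P(\tilde r)1_{X'\setminus\omega}.
\]
Pairing with $U1_Z$, we see that $r_*m_M=\tilde r_*m$. In particular, $\tilde r\in r(Z)$ almost everywhere. Define $\pi=r^{-1}\circ\tilde r$ on $X'\setminus\omega$, and $\pi=\mathrm{id}$ on $\omega$. Then $\pi_*m=m_M$. As the functions $P(r)$ are dense in $C(Z)$,
\[
Uv=1_{X'}\,v\circ\pi,\qquad v\in L^2(M).
\]
The claim about the waves follows, because $u_X^f=Uu_M^f$ by (\ref{eq:intertwine}) and (\ref{eq:identity}).

Finally, let $v\in C_c^\infty(\Mint)$ and $u=Uv$. Since $U$ is multiplicative,
\begin{equation}\label{eq:carre}
uL_Xu-\tfrac12L_X(u^2)=U\big(vL_Mv-\tfrac12L_M(v^2)\big)=U\big(|dv|_g^2\big).
\end{equation}
The functional (\ref{eq:density}) is integration against the left-hand side.
\end{proof}

\section{The isometry as a change of variables}\label{sec:support}

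In this section $X$ and $\omega$ are as in Theorem \ref{thm:hull}. On a rough manifold we define
\[
d_X(x,x')=\sup\{u(x)-u(x');\ u\text{ is Lipschitz and }|du|_h\le1\text{ almost everywhere}\}.
\]
This distance is locally comparable to the Euclidean distance in the charts. On an $\RCD$ space, $d_X$ is the given distance. The following facts hold in both classes.
\begin{itemize}
\item[(a)] Each function in $\mathcal D_1$ has a $1$-Lipschitz representative, and $d_A=d_X(\cdot,A)$ for open $A$.
\item[(b)] A function belonging to $D(L^k)$ for all $k$ is continuous.
\end{itemize}
On a rough manifold, (a) holds because $\mathcal D_1$ is a lattice that is closed under uniform limits, and (b) follows from the De Giorgi--Nash theorem. For $\RCD$ spaces, (a) is the Sobolev-to-Lipschitz property \cite{AGS}, and (b) follows from the continuity and the Gaussian bounds of the heat kernel \cite{JLZ}. By (a), bounded functions of zero energy are constant. Hence Lemma \ref{lem:one} gives $U1=1$.

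Let $S\subset X\times M$ be the support of the kernel of $U$. That is, $(x,y)\notin S$ if $1_VU1_B=0$ for some neighborhoods $V$ of $x$ and $B$ of $y$. We write
\[
S_y=\{x;\ (x,y)\in S\},\qquad S[Z]=\bigcup_{y\in Z}S_y .
\]
The set $S$ is compact, so $S[Z]$ is compact whenever $Z$ is. A finite covering argument shows that $\supp Uv\subset S[\supp v]$. Moreover, each neighborhood of $S_y$ contains $S[\overline B]$ for all small balls $B$ around $y$. As $U$ is injective, it follows that $S_y\ne\emptyset$.

\begin{lemma}\label{lem:colip}
If $y,z\in M$ and $x\in S_y$, then $d_X(x,S_z)\le d(y,z)$.
\end{lemma}
\begin{proof}
Let $\tilde A$ be the open $\epsilon$-neighborhood of $S_z$. For a small ball $A$ around $z$, we have $UL^2(A)\subset L^2(\tilde A)$. If $s>d(y,z)$, then $\{d_A<s\}$ is a neighborhood of $y$. By Lemma \ref{lem:onesided}, $U$ maps the functions supported in it to functions supported in the closed set $\{d_X(\cdot,S_z)\le s+\epsilon\}$. So $x$ lies in this set. Now let $\epsilon\to0$ and $s\to d(y,z)$.
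\end{proof}

We define $W$ as the union of all open sets $B\subset M$ with the following property: there is a measure preserving homeomorphism $\Phi$ of $B$ onto an open subset of $X$ such that
\begin{equation}\label{eq:local}
Uv=1_{\Phi(B)}\,v\circ\Phi^{-1},\qquad v\in L^2(B).
\end{equation}
Then $\omega\subset W$, and $S_y=\{\Phi(y)\}$ for $y\in B$. The local maps therefore define a single continuous open map $\Phi:W\to X$. Small balls in $W$ are matched. Applying (\ref{eq:samedist}) to shrinking balls, we obtain
\begin{equation}\label{eq:isom}
d_X(\Phi(y),\Phi(z))=d(y,z),\qquad y,z\in W.
\end{equation}
In particular, $\Phi$ is injective and (\ref{eq:local}) holds with $B=W$. By orthogonality,
\begin{equation}\label{eq:onW}
Uv=v\circ\Phi^{-1}\ \text{ on }\Phi(W),\qquad v\in L^2(M).
\end{equation}

\begin{lemma}\label{lem:convex}
The set $W$ is convex.
\end{lemma}
\begin{proof}
Suppose not. Then there is a minimizing unit speed geodesic $\gamma:[0,\ell]\to\Mint$, with end points in $W$, that passes through a point $y_0=\gamma(s_0)\in\p W$. We will show that $y_0\in W$, which is a contradiction.

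{\em Step 1: distance coordinates.}
After shortening $\gamma$ slightly, we may assume that it continues as a minimizing geodesic beyond both ends. Then it is the only shortest path between its end points, and it has no conjugate points. Consequently, every geodesic that is sufficiently $C^1$-close to $\gamma$ is minimizing, and $d$ is smooth near $(\gamma(0),y_0)$.

Choose $n$ linearly independent unit vectors at $y_0$ close to $\dot\gamma(s_0)$. Following the corresponding geodesics backwards for time $s_0$, we get points $a_1,\dots,a_n\in W$. Let $A_j$ be a small ball around $a_j$ with $\overline A_j\subset W$, and put
\[
r=(d_{A_1},\dots,d_{A_n}),\qquad \tilde r=(d_{\Phi(A_1)},\dots,d_{\Phi(A_n)}).
\]
The map $\tilde r:X\to\R^n$ is Lipschitz by (a). The map $r$ is a bi-Lipschitz chart on a small open neighborhood $B_0$ of $y_0$. If $B_0$ is small enough, then for each $y\in B_0$ the geodesic of length $\ell$ from $a_j$ through $y$ is minimizing and ends in $W$. Lemma \ref{lem:pinch} and polynomial approximation give
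\begin{equation}\label{eq:module}
U\big(\varphi(r)v\big)=\varphi(\tilde r)\,Uv,\qquad v\in L^2(B_0),\ \varphi\in C(\R^n).
\end{equation}
In particular,
\begin{equation}\label{eq:graph}
\tilde r(x)=r(y),\qquad y\in B_0,\ x\in S_y .
\end{equation}

{\em Step 2: a map from $X$ to $M$.}
By Lemma \ref{lem:colip}, $S_{y_0}$ lies within distance $d(y,y_0)$ of $\Phi(y)$, for each $y\in W$. So $S_{y_0}$ is a single point $x_0$, and $\Phi(y)\to x_0$ as $y\to y_0$ in $W$. By (\ref{eq:isom}), $x_0\notin\Phi(W)$.

Take $\chi\in C_c^\infty(B_0)$ with $\chi=1$ near $y_0$, and let $c=U\chi$. By (\ref{eq:intertwine}) and (b), $c$ is continuous. By (\ref{eq:onW}), $c(x_0)=1$. Choose $\epsilon>0$ so small that $\chi=1$ on $B=B(y_0,\epsilon)$ and $1/2<c<2$ on $B(x_0,\epsilon)$. Define
\[
V=\{x\in B(x_0,\epsilon);\ \tilde r(x)\in r(B)\},\qquad \pi=r^{-1}\circ\tilde r:V\to B .
\]
The set $V$ is open and $\pi$ is Lipschitz. Lemma \ref{lem:colip} and (\ref{eq:graph}) show that $S_y\subset\pi^{-1}(y)$ for $y\in B$. Applying (\ref{eq:module}) to $\chi$, we get
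\begin{equation}\label{eq:weighted}
Uv=1_V\,c\cdot(v\circ\pi),\qquad v\in C_c(B).
\end{equation}
As $c>0$ on $V$, this implies that $S_y=\pi^{-1}(y)$. Therefore $\pi$ is surjective and proper. It is also open, since by Lemma \ref{lem:colip} the image of a small ball $B(x,\delta)\subset V$ contains $B(\pi(x),\delta)\cap B$. Finally, as $U$ is an isometry, (\ref{eq:weighted}) gives
\begin{equation}\label{eq:push}
\pi_*(c^2m)=m_M\quad\text{on }B.
\end{equation}

{\em Step 3: injectivity for a rough manifold.}
The dimension of $X$ is $n$, because $X$ contains $\omega$. Also $x_0\notin\p X$, because $\p X\subset\omega\subset\Phi(W)$. Decreasing $\epsilon$, we may view $V$ as an open subset of $\R^n$.

Suppose that a fiber $\pi^{-1}(y)$ contains $k$ distinct points. For small $\delta$, the balls of radius $\delta$ around them are disjoint. Each has measure at least $\delta^n/C$ and is mapped into $B(y,C\delta)$. By (\ref{eq:push}), $k$ is bounded by a constant. So the fibers are finite.

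Each component of $V$ is mapped onto $B$, since $\pi$ is open and proper and $B$ is connected. A point of the nonempty set $B\cap W$ has just one preimage. Hence $V$ is connected.

We now use the theorem of Chernavskii and V\"ais\"al\"a \cite{Ch,Va}, see also \cite[Section I.4]{Ri}: if a continuous open map from a domain of $\R^n$ to $\R^n$ has discrete fibers, then its local indices are nonzero and all have the same sign. The degree of the proper map $\pi$ is the sum of the local indices over any fiber. Over $B\cap W$, $\pi$ is the homeomorphism $\Phi^{-1}$, so the degree is $\pm1$. Thus each fiber is a single point.

{\em Step 4: injectivity for an $\RCD$ space.}
Let $y\in B$ and $x\in S_y$. On the minimizing geodesic from $a_1$ to $y$, let $b$ be the point on $\p A_1$. Let $b'$ be a slightly later point, such that the segment from $b$ to $b'$ lies in $W$. By (\ref{eq:graph}) and Lemma \ref{lem:colip},
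\[
d_X(\Phi(b),x)\ge d(b,y),\qquad d_X(\Phi(b'),x)\le d(b',y).
\]
Together with (\ref{eq:isom}), this shows that the image of the segment under $\Phi$, followed by a shortest path from $\Phi(b')$ to $x$, is a minimizing geodesic of length $d(b,y)$. Its length and its initial segment do not depend on $x\in S_y$. By Deng's theorem \cite{De}, two minimizing geodesics of equal length in an $\RCD$ space coincide if they share an initial segment. So $S_y$ is a single point.

{\em Step 5: conclusion.}
In both cases $\pi:V\to B$ is a homeomorphism, and (\ref{eq:weighted}) gives $UL^2(B)=L^2(V)$. Then $U(1-1_B)$ vanishes on $V$. So on $V$ we have $c=U1_B=U1=1$. By (\ref{eq:weighted}) and (\ref{eq:push}), the map $\pi^{-1}$ preserves measure and satisfies (\ref{eq:local}). Hence $B\subset W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Take $U$ from Lemma \ref{lem:isometry}. The set $W$ is convex by Lemma \ref{lem:convex}, and $\Phi$ preserves measure and distances by (\ref{eq:local}) and (\ref{eq:isom}). If $W=M$, then $\Phi(M)$ is open and compact, so it is the whole of $X$.

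For a rough manifold, $\Phi$ is locally bi-Lipschitz. The computation (\ref{eq:carre}) is valid for $v\in C_c^\infty(W\cap\Mint)$, and it gives
\[
|d(v\circ\Phi^{-1})|_h^2=|dv|_g^2\circ\Phi^{-1}\quad\text{almost everywhere}.
\]
The chain rule and polarization yield $\Phi^*h=g$.
\end{proof}

Note that after the choice of $U$, this proof used only (\ref{eq:intertwine}) and (\ref{eq:identity}).

\begin{lemma}\label{lem:span}
Let $\omega\supset\p M$ be open. If $M$ is simple, or if there is a strictly convex function on a neighborhood of $M\setminus\omega$, then $\omega$ spans $M$.
\end{lemma}
\begin{proof}
In a simple manifold, each point of $M\setminus\omega$ lies on a minimizing geodesic with end points in $\omega\cap\Mint$.

In the second case, let $\varphi$ be the function, and suppose that $W\supset\omega$ is convex and $W\ne M$. Let $y_0$ be a maximum point of $\varphi$ on the compact set $M\setminus W\subset\Mint$. As $n\ge2$, there is a geodesic $\gamma$ with $\gamma(0)=y_0$ and $d\varphi(\dot\gamma(0))=0$. For small $s>0$ we have $\varphi(\gamma(\pm s))>\varphi(y_0)$, so $\gamma(\pm s)\in W$. The segment $\gamma([-s,s])$ is minimizing, whence $y_0\in W$. This is a contradiction.
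\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Choose the extension $\hat M$ in Lemma \ref{lem:collar} to be simple or to carry a strictly convex function. By Lemma \ref{lem:span}, $\omega=\hat M\setminus M$ spans $\hat M$. The proof of Theorem \ref{thm:hull}, applied to $\hat U$, gives a bi-Lipschitz homeomorphism $\hat M\to\hat X$ that fixes $\overline\omega$ and preserves the measure and the metric tensor. Its restriction to $M$ is the required map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
Let $\Phi$ be given by Theorem \ref{thm:boundary}, and extend it to $\R^n$ as the identity. Both $g$ and $h$ are scalar multiples of the Euclidean metric. So $\Phi$ is a $1$-quasiconformal homeomorphism of $\R^n$, and therefore a M\"obius transformation. This is Weyl's lemma for $n=2$, and the Liouville theorem of \cite{Ge} for $n\ge3$. Since $\Phi$ fixes an open set, it is the identity. Thus $\rho=\rho_0$ and $\rho/\sigma=\rho_0/\sigma_0$.
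\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ricci}]
The volumes of $X_j$ are bounded above by Bishop's inequality, and below by the volume of $\omega$. So every subsequence has a further subsequence converging in the measured Gromov--Hausdorff sense to an $\RCD$ space $X$. We may assume that the inclusions $\omega\to X_j$ converge locally uniformly.

For each $y\in\omega$ there is $\epsilon>0$, independent of $j$, such that the inclusion maps $B(y,\epsilon)$ onto a ball of radius $\epsilon$ in $X_j$ and preserves distances on it. Hence the limit map is a measure preserving open embedding, and $X$ contains $\omega$.

Heat kernels converge under measured Gromov--Hausdorff convergence \cite[Theorem 3.3]{AHT}. Therefore $R_Xe^{-tL_X}R_X^*=R_Me^{-tL_M}R_M^*$ for all $t>0$. By uniqueness of the Laplace transform, the corresponding spectral measures coincide, so (\ref{eq:data}) holds. Theorem \ref{thm:hull} shows that $X$ is isometric to $M$. As the subsequence was arbitrary, $X_j\to M$. The last claim now follows from the theorem of Cheeger and Colding \cite[Theorem A.1.12]{CC}: closed $n$-manifolds with a uniform lower Ricci bound that converge to a closed smooth $n$-manifold are eventually diffeomorphic to it.
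\end{proof}

\end{document}
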